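\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newcommand{\rem}{\smallskip\noindent\textit{Remark.} }
\newcommand{\Fl}{\overline{\mathbb F}_l}
\newcommand{\Zl}{\mathbb Z_l}
\newcommand{\BC}{\mathcal{BC}}
\newcommand{\OC}{\mathcal O}
\newcommand{\EC}{\mathcal E}
\newcommand{\FC}{\mathcal F}
\newcommand{\VC}{\mathcal V}
\newcommand{\SC}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\KF}{\mathfrak K}
\newcommand{\uF}{\mathfrak u}
\newcommand{\gau}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

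\begin{document}
\title{Local Ihara's lemma for moduli spaces of local shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boyer proved that the irreducible mirabolic subrepresentations of the middle mod $l$ cohomology of the Lubin--Tate tower are non-degenerate. We extend this local Ihara lemma, for cohomology with compact supports, to all moduli spaces of local shtukas for $GL_n$ and its inner forms. The local field, the prime $l\neq p$ and the Satake sheaf are arbitrary. The proof is local. It attaches supports to cohomology classes by means of a Runge theorem and of bounded plurisubharmonic functions. As applications we obtain the $l$-adic version of the theorem and an Ihara lemma in its original form for these spaces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Ihara's lemma excludes one-dimensional representations of $GL_2(\mathbb Q_p)$ from the non-Eisenstein part of spaces of modular forms modulo $l$. Clozel, Harris and Taylor \cite{CHT} conjectured that in higher rank all irreducible subrepresentations are generic; see \cite{YaX} for cases where $l$ is banal. Boyer \cite{Boy1} found a local counterpart. For the Lubin--Tate tower of height $n$ over a $p$-adic field, he showed that every irreducible subrepresentation of the mirabolic group in the mod $l$ reduction of $H^{n-1}_c$, or of $H^{n-1}$, is non-degenerate. He related this property to the representations of Emerton and Helm \cite{EH}, for which Kirillov models are constructed in \cite{MM}.

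Boyer's proof is global. It uses the vanishing cycles of Harris--Taylor Shimura varieties and the explicit description of the $\overline{\mathbb Q}_l$-cohomology of the tower. We give a local argument which requires no knowledge of the cohomology and applies to all local shtukas of linear type.

Let $K$ be a non-archimedean local field of residue characteristic $p$, and let $l\neq p$. Let $D$ be a central division algebra over $K$. We view $G=GL_m(D)$ as the automorphism group of a semistable bundle $\EC'$ of rank $n$ on the Fargues--Fontaine curve, and we denote by $P\subset G$ the mirabolic subgroup. Let $\EC$ be any bundle of rank $n$, and let $\xi$ be any finite-dimensional algebraic representation of $GL_n$ over $\Fl$. The space $M$ of modifications $\EC'\dashrightarrow\EC$ at a fixed point carries a Satake sheaf $\SC_\xi$, and we put
\[H=H^0_c(M,\SC_\xi).\]
For $\xi$ minuscule, the support of $\SC_\xi$ is a local Shimura variety at infinite level, of some dimension $d$, and $H$ is its group $H^d_c(-,\Fl)$. The Lubin--Tate tower is the case where $\EC'=\OC^n$ and $\EC=\OC(1/n)$, cf. \cite{SW}.

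\begin{thm*} (cf. theorem \ref{thm-main} and corollary \ref{cor-stab}) \\
For all $K$, $l$, $D$, $m$, $\EC$ and $\xi$, every non-zero $P$-subrepresentation of $H$ is non-degenerate. In other words, $H$ embeds in its Kirillov model. Moreover every non-zero vector of $H$ has compact stabilizer in $G$, and $H=0$ if $\EC$ is not semistable.
\end{thm*}

\rem By fusion \cite[IX.2, IX.3]{FS}, the cohomology of a space with several legs is the group $H$ attached to a tensor product. Such spaces are therefore covered, and so are Weil restrictions of $G$. The half of Boyer's theorem about cohomology without supports is not recovered: it is false in this generality, cf. \S\ref{ss-limits}.

\smallskip
The proof has three steps. In \S\ref{s-runge} we show that if $W\subset M$ is a sublevel set of a plurisubharmonic function, then $H^0_c(W,\SC_\xi)\to H$ is injective. This is an analogue of the theorem of Andreotti and Narasimhan on Runge pairs \cite{AN}. The argument includes vanishing below the middle degree, which for local Shimura varieties is the expected consequence of their conjectural Steinness, cf. \cite[conjecture 1.10]{Han1} and \cite{YaJ}. We need the relative statement, and we do not use Steinness.

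In \S\ref{ss-supp} we use the fact that the components of $M$ are exhausted by a \emph{bounded} plurisubharmonic function. It follows that a class supported on each of two convex sets is supported near their intersection. If a class is invariant under a unipotent subgroup, this pushes its support arbitrarily far into a cusp.

In \S\ref{ss-cusp} we show that such cusps contribute nothing to the partial Whittaker coinvariants. The model here is the support condition for Whittaker functions, in the geometric form which it takes in \cite{FGV}. The last section contains the applications.

\section{Review on the mirabolic group}

\subsection{Persistence of non-degeneracy}

Put $\Lambda=\Fl$ and fix a non-trivial smooth character $\psi_0:K\to\Lambda^\times$. All representations are smooth.

\begin{nota}
For $k\le m$ we embed $GL_k(D)$ in the upper left corner of $G$. Let $P_k\subset GL_k(D)$ be the group of matrices with last row $(0,\dots,0,1)$, and let $V_k\simeq D^{k-1}$ be its unipotent radical. Put $P=P_m$ and $N_k=V_{k+1}\cdots V_m$, so that $N=N_1$ is the upper unitriangular group. For $u\in N$ put
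\[\psi(u)=\psi_0\bigl(\mathrm{trd}(u_{1,2}+\dots+u_{m-1,m})\bigr).\]
We write $\tau_{[k]}$ for the $(N_k,\psi)$-coinvariants of $\tau$.
\end{nota}

The functor $\tau\mapsto\tau_{[k]}$ is exact, because $N_k$ is a union of pro-$p$ groups. It sends representations of $P$ to representations of $P_k$, and it is the functor $(\Phi^-)^{m-k}$ of \cite{BZ} and \cite[III.1]{Vig}.

\begin{defin}
A representation $\tau$ of $P$ is \emph{non-degenerate} if $\tau_{N,\psi}\neq0$. It has the \emph{persistence property} if all its non-zero subrepresentations are non-degenerate.
\end{defin}

\rem The kernel of the Kirillov map $\tau\to\Ind_N^P\tau_{N,\psi}$ is the largest degenerate subrepresentation of $\tau$. Thus persistence means that this map is injective. If $D=K$, it implies that every irreducible subrepresentation is isomorphic to $\tau_{nd}=\mathrm{ind}_N^P\psi$.

\begin{lemma}\label{lem-crit}
Suppose that for $2\le k\le m$ the space $\tau_{[k]}$ has no non-zero $V_k$-fixed vector. Then $\tau$ has the persistence property.
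\end{lemma}

\begin{proof}
Let $\tau'\subset\tau$ be non-zero and degenerate. Then $\tau'_{[m]}\ne0$ and $\tau'_{[1]}=0$, so there is $k\ge2$ with $\tau'_{[k]}\neq0$ and $\tau'_{[k-1]}=0$. The group $GL_{k-1}(D)$ permutes the non-trivial characters of $V_k$ transitively. Hence the coinvariants of $\tau'_{[k]}$ vanish for all these characters, and $V_k$ acts trivially on $\tau'_{[k]}\subset\tau_{[k]}$. This contradicts the hypothesis.
\end{proof}

\section{Review on the geometric objects}

\subsection{Conventions}\label{ss-conv}

Let $\varpi$ be a uniformizer of $K$ and $\mathbb F_q$ its residue field. Let $C$ be the tilt of $\widehat{\overline K}$; it contains an algebraic closure of $\overline{\mathbb F}_p(\pi)$ as a dense subfield. We work with locally spatial diamonds over $C$, partially proper unless they are affinoid.

For such a diamond $T$, let $[T]$ be the locally compact space of its rank one points. Subdiamonds will be described by conditions on $[T]$, and the words open, closed and compact refer to $[T]$. When we compute cohomology with constant coefficients, we identify an affinoid with its canonical compactification, which has the same cohomology.

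We use the formalism of \cite{ECD}. In particular $R\Gamma_c$ satisfies base change, excision and Mayer--Vietoris. It commutes with increasing unions of open subsets and with filtered intersections of closed subsets. We also use the following two facts.
\begin{enumerate}
\item[(a)] Let $\widetilde T\to T$ be a torsor under a group $\Gamma$ which is an increasing union of open pro-$p$ subgroups. The coinvariants of $R\Gamma_c(\widetilde T,\Lambda)$ for a character of $\Gamma$ are computed by $R\Gamma_c$ of the associated local system on $T$. If $\Gamma$ is pro-$p$, then $H^i_c(T,\Lambda)=H^i_c(\widetilde T,\Lambda)^\Gamma$.
\item[(b)] If a connected group diamond acts on $T$ and on a sheaf, then its $C$-points act trivially on $H^i_c$. Indeed, by base change the action is an automorphism of a constant sheaf on a connected space.
\end{enumerate}

\begin{defin}
A function $\phi:[T]\to\mathbb R_{\ge0}$ is \emph{plurisubharmonic}, or \emph{psh}, if its pullback to every affinoid perfectoid $Y\to T$ is a uniform limit of functions $\max(|f_1|,\dots,|f_a|)^{1/b}$ with $f_i\in\OC(Y)$. An intersection of sets $\{\phi\le1\}$, with $\phi$ psh, is called \emph{convex}.
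\end{defin}

Psh functions are continuous and include the positive constants. They are stable under maxima, products, pullback and locally uniform limits. By the approximation lemma \cite[corollary 6.7]{Sch}, the absolute value of a function on an untilt is psh.

\subsection{Two gauges on Banach--Colmez spaces}

Let $\mathcal X=\mathcal Y/\varphi^{\mathbb Z}$ be the Fargues--Fontaine curve, and write $B$ for the ring of functions on $\mathcal Y$ over a varying affinoid perfectoid base. Fix a classical point $x\in\mathcal Y$ with residue field $\widehat{\overline K}$. We use the same letter for a classical point of $\mathcal Y$ and for its image in $\mathcal X$.

A bundle $\VC$ on $\mathcal X$ is \emph{positive} if all its slopes are $>0$. Let $\BC(\VC)$ be its space of sections. We trivialize bundles over $\mathcal Y$ by Dieudonn\'e--Manin bases. A section of a positive bundle is then a vector whose entries $f\in B$ satisfy equations $\varphi^af=\varpi^bf$ with $a,b>0$.

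By \cite[II.2.2, II.2.16, II.3.3]{FS}, the space $\BC(\OC(1))$ is the perfectoid open unit disc $\mathbb D$, and $(\BC(\VC)\setminus\{0\})/K^\times$ is proper. For $\VC$ positive, $\BC(\VC)$ is a quotient of an open polydisc on which $\varpi$ acts as a contraction. In particular it is connected, and each compact subset lies in a compact subset stable under $\varpi$.

\begin{nota}
Let $y\in\mathcal Y$ be a classical point. For a vector or a matrix $v$, let $\|v\|_y$ be the maximum of the absolute values of the entries of $v(y)$, normalized so as to extend the absolute value of $K$. Let $\Sigma$ be a finite set of classical points whose images in $\mathcal X$ are distinct and different from $x$. We put $\|v\|=\max_{y\in\Sigma}\|v\|_y$.
\end{nota}

\begin{lemma}\label{lem-norm}
Let $\VC_1,\dots,\VC_a$ be positive, and let $\Sigma$ be large enough. Then $\|\cdot\|$ is psh on each $\BC(\VC_i)$, with compact sublevel sets. Moreover there is $\kappa>0$ with the following property. For all non-zero sections $v_i$ of $\VC_i$ over a geometric point, there is $y\in\Sigma$ such that $\|v_i\|_y>\kappa\|v_i\|$ for every $i$.
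\end{lemma}

\begin{proof}
The number of zeros of a non-zero section is at most the largest slope of the bundle. So if $\Sigma$ is large, some $y\in\Sigma$ is a zero of none of the $v_i$. In particular $\|\cdot\|$ vanishes only at $0$. It is homogeneous, so the shell $\{|\varpi|\le\|v\|\le1\}$ is compact by properness. The closed set $\{\|v\|\le1\}$ lies in any $\varpi$-stable compact set containing the shell and $0$, so it is compact. Finally, the function $\max_y\min_i\|v_i\|_y/\|v_i\|$ is continuous and positive on the product of the shells.
\end{proof}

The second gauge is bounded. It comes from the functions $N_k$ of \cite[\S1.4]{FF}.

\begin{lemma}\label{lem-gauge}
For $\VC$ positive there is a psh function $v\mapsto\gau v$ on $\BC(\VC)$, with values in $[0,1)$, such that $\{\gau v\le s\}$ is compact for all $s<1$. It is unchanged when $v$ is multiplied by an invertible matrix with entries in $\OC_{\breve K}$.
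\end{lemma}

\begin{proof}
Work over an affinoid perfectoid base $Y$, at a rank one point with completed residue field $L$. For a bounded element $f=\sum_{i\gg-\infty}[x_i]\varpi^i$ of $B$, put
\[\gau f=\max_{i\le0}|x_i|,\qquad |f|_\rho=\sup_i|x_i|\rho^i\quad(0<\rho<1).\]
For $\alpha\in L$, we have $\gau f\le|\alpha|$ if and only if $f$ lies in
\[[\alpha]\,W_{\OC_K}(\OC_L)[1/\varpi]+\varpi W_{\OC_K}(L).\]
This set is an $\OC_{\breve K}$-module. Hence $\gau\cdot$ is ultrametric and is not increased by multiplication by $\OC_{\breve K}$. Since $\gau f\le|f|_\rho$, it extends by continuity to $B$. On $[Y]$ the extension is a uniform limit of functions $\max_{i\le0}|x_i|$ with $x_i\in\OC(Y)$, so it is psh. The identities
\[\gau{\varphi f}=\gau f^q,\qquad |f|_\rho=\sup_{i\in\mathbb Z}\rho^{-i}\gau{\varpi^if}\]
also extend by continuity.

Suppose that $\varphi^af=\varpi^bf$ with $a,b>0$. Then $\gau{\varpi^{bi}f}=\gau f^{q^{ai}}$ for all $i\in\mathbb Z$. The left side tends to $0$ as $i\to+\infty$, so $\gau f<1$. If $\gau f\le s<1$, then
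\[|f|_\rho\le\max\Bigl(1,\ \sup_{i\ge0}\rho^{-i}s^{q^{a\lfloor i/b\rfloor}}\Bigr)<\infty .\]
Define $\gau v$ as the maximum of $\gau f$ over the entries $f$ of $v$. The Gauss norms control the values at classical points, so each $\|\cdot\|_y$ is bounded on $\{\gau v\le s\}$. This closed set is therefore compact by lemma \ref{lem-norm}.
\end{proof}

\subsection{Moduli spaces of local shtukas}\label{ss-sht}

Write $\EC'=\FC^m$, where $\FC$ is stable of rank $r$ with endomorphism algebra $D$. Thus $n=mr$ and $G\subset GL_n(\breve K)$. The group $H$ is unchanged if we replace $\EC$ by $\EC(ax)$ and twist $\xi$ by the corresponding power of the determinant. Taking $a$ large, we may assume that $\mathcal Hom(\FC,\EC)$ is positive and that $\SC=\SC_\xi$ is supported on modifications which are morphisms $\EC'\to\EC$.

From now on $M$ is the space of morphisms
\[S=(S_1|\cdots|S_m):\FC^m\longrightarrow\EC\]
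which are isomorphisms outside $x$. We view $S$ as an $n\times n$ matrix over $B$. An element $g\in G$ acts by $S\mapsto Sg^{-1}$, and $\Aut(\EC)$ acts by left multiplication.

The determinant of $S$ is a $K^\times$-multiple of a fixed section. The valuation $h$ of this multiple gives a decomposition $M=\coprod_hM^{(h)}$, and each $M^{(h)}$ is closed in $\BC(\mathcal Hom(\EC',\EC))$.

\begin{nota}
We fix $h$ and write $M^\circ=M^{(h)}$ and $H^\circ=H^0_c(M^\circ,\SC)$. By lemma \ref{lem-gauge}, the sets $\{\gau S\le s\}\subset M^\circ$ with $s<1$ are compact and convex, and their interiors cover $M^\circ$.
\end{nota}

Let $t\in B^{\varphi=\varpi}$ have a simple zero at $x$. Let $M^\lambda$ be the locus where the elementary divisors of $S$ at $x$ are $t^{\lambda_1},\dots,t^{\lambda_n}$, with $\lambda_1\le\dots\le\lambda_n$. Put $d_\lambda=\sum_{i>j}(\lambda_i-\lambda_j)$. We use the following facts from \cite[III.4.5, VI.2, VI.7]{FS}.
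\begin{enumerate}
\item[(i)] Sending $S$ to the lattice spanned by its columns at $x$ makes $M$ a $G$-torsor over an open subset of a Schubert variety of the $B_{dR}^+$-Grassmannian.
\item[(ii)] The sheaf $\SC$ comes from the local Hecke stack. Its cohomology sheaves on $M^\lambda$ are constant of finite rank, equivariantly for $G\times\Aut(\EC)$, and vanish in degrees $>-d_\lambda$.
\item[(iii)] For $\KF\subset G$ open and pro-$p$, the Verdier dual $\SC^\vee$ of $\SC$ on $M/\KF$ is again a Satake sheaf.
\end{enumerate}

\section{Some Runge pairs}\label{s-runge}

\subsection{The case of affinoids}

For $Y'=\emptyset$ the next statement is the Artin vanishing theorem for affinoids, cf. \cite{Ber96,Han2}. Our proof of the relative case is close to that of \cite[lemma 3.4.1]{Boy1}.

\begin{propo}\label{prop-aff}
Let $Y$ be an affinoid rigid space which is \'etale over $\mathbb A^d_C$, and let $Y'\subset Y$ be a Weierstrass domain. Then $H^i(Y,Y';\Lambda)=0$ for $i>d$.
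\end{propo}

\begin{proof}
We may take coefficients in $\mathbb F_l$. By the exact sequence of a triple, we may assume that $Y'$ is defined by a single inequality. The equations of an \'etale affinoid may be perturbed \cite[\S1.7]{Hub}, so we may take them, and the inequality, to be polynomial over a finite extension of $\overline{\mathbb F}_p(\pi)$.

We thus obtain a smooth affine curve over $\overline{\mathbb F}_p$, a function $\pi$ on it whose only zero is a simple zero at a point $o$, and a flat affine scheme $\mathfrak Y$ of finite type over the curve, of dimension $\le d+1$. The geometric rigid fibre of the $\pi$-adic completion of $\mathfrak Y$ is $Y$, and $Y'=\{|g|\le|\pi|^a\}$ for some $g\in\OC(\mathfrak Y)$.

Let $\mathfrak B$ be the blow-up of the ideal $(g,\pi^a)$. It is the union of two affine charts $\mathfrak Y'$ and $\mathfrak Y''$, on which $\pi^a$ and $g$ respectively generate this ideal. The tube of $\mathfrak Y'$ is $Y'$. Its complement $Z$ is the zero locus of $\pi^a/g$ in $\mathfrak Y''$, and lies in the special fibre $\mathfrak B_o$. The comparison theorem for nearby cycles \cite[\S5]{Ber94} gives
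\[R\Gamma(Y,Y')=R\Gamma_Z(\mathfrak B_o,R\Psi\,\mathbb F_l).\]
In particular these groups are finite. After a finite base change we may assume that the inertia group $I$ at $o$ acts trivially on them.

Let $j$ be the inclusion of $\mathfrak B\setminus\mathfrak B_o$. The cone of $j_!\mathbb F_l\to Rj_*\mathbb F_l$ is $R\Gamma(I,R\Psi\,\mathbb F_l)$, and $R\Gamma_Z$ kills $Rj_*\mathbb F_l$. Hence
\[R\Gamma\bigl(I,R\Gamma(Y,Y')\bigr)=R\Gamma_Z(\mathfrak Y'',j_!\mathbb F_l)[1].\]
Both $\mathfrak Y''$ and $\mathfrak Y''\setminus Z$ are affine of dimension $\le d+1$. By Artin's theorem \cite[XIV.3.2]{SGA}, the right side lies in degrees $\le d+1$.

Let $i$ be the largest degree with $H^i(Y,Y')\neq0$. The group $I$ has $l$-cohomological dimension $1$, so in degree $i+1$ the left side has cohomology $H^1(I,H^i(Y,Y'))\neq0$. Thus $i\le d$.
\end{proof}

\begin{corol}\label{cor-aff}
Let $Y_\infty$ be the perfection of a pro-finite \'etale cover of such a $Y$. Let $Q\subset Y_\infty$ be convex and let $f$ be psh. Then $H^i_c(Q\cap\{f>1\},\Lambda)=0$ for $i>d$.
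\end{corol}

\begin{proof}
This group is $H^i(Q,Q')$, where $Q'=Q\cap\{f\le1\}$. By the definition of psh functions, $Q$ and $Q'$ are filtered intersections of Weierstrass domains. These can be defined by functions coming from finite \'etale covers of $Y$. So $H^i(Q,Q')$ is a filtered colimit of groups which vanish by proposition \ref{prop-aff}.
\end{proof}

\subsection{Caps}

\begin{defin}
A \emph{cap} in $T$ is a relatively compact subset of the form $Q\cap\{f>1\}$, with $Q$ convex and $f$ psh.
\end{defin}

The next lemma adapts the usual construction of peak points on a Shilov boundary.

\begin{lemma}\label{lem-peak}
Let $\CC=Q\cap\{f>1\}$ be a non-empty cap, $g$ a bounded psh function and $\epsilon>0$. There is a psh function $f_1$ such that $\{f_1>1\}\subset\{f>1\}$, the cap $Q\cap\{f_1>1\}$ is non-empty, and $g$ varies by at most $2\epsilon$ on it.
\end{lemma}

\begin{proof}
The function $f$ attains a maximum $\alpha>1$ on $\CC$. Let $\gamma$ be the maximum of $g$ on the compact set $\CC\cap\{f=\alpha\}$. By compactness there is $\beta\in(1,\alpha)$ such that $g<\gamma+\epsilon$ on $\CC\cap\{f>\beta\}$. If $\gamma\le\epsilon$, take $f_1=f/\beta$. Otherwise take
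\[f_1=(f/\alpha)^b\,g/(\gamma-\epsilon),\]
with $b$ so large that $f_1\le1$ wherever $f\le\beta$. On $Q\cap\{f_1>1\}$ we have $\beta<f\le\alpha$, hence $|g-\gamma|<\epsilon$. This set contains the points of $\CC$ where $f=\alpha$ and $g=\gamma$.
\end{proof}

\begin{propo}\label{prop-morse}
Let $T$ be a $G$-torsor over an open subset $O$ of $\mathbb D^d$. For every cap $\CC$ in $T$ and every $i>d$, we have $H^i_c(\CC,\Lambda)=0$.
\end{propo}

\begin{proof}
The monodromy group of $T$ at a point of $[O]$ is compact, so it lies in a compact open subgroup $\KF$. The \'etale map $T/\KF\to O$ then has a section at this point, hence on a neighbourhood \cite[theorem 3.4.1]{Ber93}. So $[O]$ is covered by the interiors of affinoids over which $T$ is a disjoint union of pro-finite \'etale covers. Call these affinoids small.

The topology of $[\mathbb D^d]$ is defined by the absolute values of polynomials, which are bounded psh functions. By compactness there are polynomials $g_1,\dots,g_a$ and $\epsilon>0$ with the following property: any subset of $\CC$ on which each $|g_j|$ varies by at most $2\epsilon$ lies over a small affinoid.

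Suppose that $c\in H^i_c(\CC,\Lambda)$ is non-zero, with $i>d$. Consider the intersections of $\CC$ with convex sets on which $c$ remains non-zero. Since $H^i_c$ commutes with filtered intersections, Zorn's lemma gives a minimal one, $\CC'=Q'\cap\{f>1\}$.

Apply lemma \ref{lem-peak} successively to $|g_1|,\dots,|g_a|$. We obtain a non-empty cap $\CC''=Q'\cap\{f_1>1\}$, open in $\CC'$, which lies over a small affinoid. By corollary \ref{cor-aff}, $H^i_c(\CC'',\Lambda)=0$. So $c$ remains non-zero on $\CC'\cap\{f_1\le1\}$, which contradicts minimality.
\end{proof}

\subsection{The case of $M$}

\begin{thm}\label{thm-runge}
Let $Q\subset M^\circ$ be compact and convex, let $f$ be psh, and put $Q'=Q\cap\{f\le1\}$. For every Satake sheaf $\SC$ and every $i>0$, we have $H^i(Q,Q';\SC)=0$.
\end{thm}

\begin{proof}
Put $\CC=Q\setminus Q'$. By \S\ref{ss-sht}(ii), it suffices to prove that $H^i_c(\CC\cap M^\lambda,\Lambda)=0$ for $i>d_\lambda$.

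\smallskip\noindent\textit{First step: reduction to a cell.}
Put $e_j=\lambda_1+\dots+\lambda_j$. Let $M^{\le\lambda}$ be the closed subspace where, for all $j$, the $j\times j$ minors of $S$ are divisible by $t^{e_j}$ at $x$. For a permutation $w$, define a psh function on $M^{\le\lambda}$ by
\[\Delta_w=\prod_{j=1}^n\ \max_{|I|=j}\ \bigl|\bigl(t^{-e_j}\det S_{w\{1,\dots,j\},\,I}\bigr)(x)\bigr| .\]
Let $\Omega_w$ be the cell formed by the lattices $w\,u\,t^\lambda(B_{dR}^+)^n$, with $u$ lower unitriangular over $B^+_{dR}$. Reducing $w^{-1}S$ to lower triangular form by column operations shows that $\{\Delta_w>0\}$ is the preimage of $\Omega_w$. By Gaussian elimination with pivoting, the union of these open sets is $M^\lambda$.

Rescale the $\Delta_w$ so that they are $\le1$ on $Q_\lambda=Q\cap M^{\le\lambda}$. Then $\CC\cap M^\lambda$ is the increasing union of its open subsets $Q_\lambda\cap\{f^b\max_w\Delta_w>1\}$, for $b\ge1$. Order the permutations. Each of these subsets is filtered by the caps
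\[Q_\lambda\cap\{f^b\Delta_{w'}\le1\text{ for all }w'<w\}\cap\{f^b\Delta_w>1\}.\]
On such a cap $\Delta_w$ is bounded below. It therefore suffices to treat caps in the preimage of a single cell $\Omega_w$.

\smallskip\noindent\textit{Second step: covering the cell by a polydisc.}
Let $\mathcal U$ be the group of lower unitriangular matrices $u$ whose entries below the diagonal satisfy $u_{ij}\in B^{\varphi=\varpi^{\lambda_i-\lambda_j}}$ if $\lambda_i>\lambda_j$, and $u_{ij}=0$ otherwise. Apply the exact sequences
\[0\to Kt^a\to B^{\varphi=\varpi^a}\to B_{dR}^+/t^a\to0\]
by induction on $i-j$. They give $\Omega_w\simeq\mathcal U/\Gamma$, where $\Gamma$ is the subgroup defined by $u_{ij}\in Kt^{\lambda_i-\lambda_j}$.

For $\Sigma$ large, the subgroups $\mathcal U_R=\{\|u_{ij}\|\le R^{i-j}\}$ are compact and convex, their interiors cover $\mathcal U$, and $\Gamma\cap\mathcal U_R$ is pro-$p$. Let $\CC_0$ be a cap over $\Omega_w$. For $R$ large, $\CC_1=\CC_0\times_{\Omega_w}\mathcal U_R$ is a torsor over $\CC_0$ under $\Gamma\cap\mathcal U_R$, and it is a cap in the pullback of $M$ to $\mathcal U$.

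There are exact sequences $0\to\OC^{a-1}\to\OC(1)^a\to\OC(a)\to0$ for $a\geq 1$ \cite[II.3.1]{FS}. They present the space $\mathcal U$ as a quotient of $\BC(\OC(1)^{d_\lambda})=\mathbb D^{d_\lambda}$ by a finite-dimensional $K$-vector space. Repeat the preceding construction with the subgroups $\{\|v\|\le R\}$. We obtain a torsor $\CC_2\to\CC_1$ under a pro-$p$ group, which is a cap in the pullback of $M$ to $\mathbb D^{d_\lambda}$.

This pullback is a $G$-torsor over an open subset, by \S\ref{ss-sht}(i). So $H^i_c(\CC_2,\Lambda)=0$ for $i>d_\lambda$ by proposition \ref{prop-morse}. The same holds for $\CC_1$ and $\CC_0$ by \S\ref{ss-conv}(a).
\end{proof}

\begin{corol}\label{cor-inj}
Let $\phi$ be psh on $M^\circ$ and put $W=\{\phi<1\}$. Then $H^i_c(W,\SC)=0$ for $i<0$, and $H^0_c(W,\SC)\to H^\circ$ is injective.
\end{corol}

\begin{proof}
For $\KF\subset G$ open and pro-$p$, the function $\max_{g\in\KF}\phi\circ g$ is psh, being a locally uniform limit of finite maxima. As $\KF$ shrinks, the sets where it is $<1$ increase to $W$. So we may assume that $\phi$ is invariant under some $\KF$. After shrinking $\KF$, the function $\gau S$ is invariant too, and it suffices to argue on $M^\circ/\KF$.

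For $s<1$, put
\[W_s=\{\max(\phi,\gau S)<s\},\qquad Q_s=\{\max(\phi,\gau S)\le s\}.\]
Let $c\in H^i_c(W/\KF,\SC)$ be non-zero. It comes from a class $c_s$ on some $W_s/\KF$. By Verdier duality there is $\theta\in H^{-i}(W/\KF,\SC^\vee)$ with $(c,\theta)\ne0$. This pairing depends only on the restriction of $\theta$ to $W_s/\KF$, so $\theta$ is non-zero on $Q_s/\KF$. Theorem \ref{thm-runge}, applied to $\SC^\vee$ and the pair $(Q_s,\emptyset)$, gives $i\ge0$.

Now let $i=0$ and suppose that $c$ vanishes in $H^\circ$. Then $c_s$ vanishes on $\{\gau S<s'\}/\KF$ for some $s'\in(s,1)$. Apply theorem \ref{thm-runge} to the pair $(\{\gau S\le s'\},Q_s)$ and take $\KF$-invariants. It shows that the restriction of $\theta$ to $Q_s/\KF$ extends to $\{\gau S\le s'\}/\KF$. Hence $(c,\theta)=0$, a contradiction.
\end{proof}

\section{Non-degeneracy of subrepresentations}

\subsection{Supports of cohomology classes}\label{ss-supp}

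For $W\subset M^\circ$ open, let $H(W)\subset H^\circ$ be the image of $H^0_c(W,\SC)$.

\begin{propo}\label{prop-inter}
Let $\phi_1,\phi_2$ be psh functions on $M^\circ$ which are bounded by $1$, and let $0<s<1$. Then
\[H(\{\phi_1<s\})\cap H(\{\phi_2<s\})\subset H\bigl(\{\phi_1<\sqrt s\}\cap\{\phi_2<\sqrt s\}\bigr).\]
\end{propo}

\begin{proof}
Put $W=\{\phi_1\phi_2<s\}$ and $W_a=W\cap\{\phi_a<\sqrt s\}$ for $a=1,2$. Then $W=W_1\cup W_2$. Since both functions are bounded by $1$, we have $\{\phi_a<s\}\subset W_a$.

A class in the left side therefore comes from classes $c_a\in H^0_c(W_a,\SC)$. By corollary \ref{cor-inj}, $c_1$ and $c_2$ have the same image in $H^0_c(W,\SC)$. By Mayer--Vietoris they come from $H^0_c(W_1\cap W_2,\SC)$.
\end{proof}

\begin{corol}\label{cor-stab}
Every non-zero vector of $H$ has compact stabilizer in $G$. If $\EC$ is not semistable, then $H=0$.
\end{corol}

\begin{proof}
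A vector has finitely many components in $H=\bigoplus_hH^0_c(M^{(h)},\SC)$, so its stabilizer preserves each $M^{(h)}$. We may thus take a non-zero $c\in H(\{\gau S<s\})$. Put $Q=\{\gau S\le\sqrt s\}$.

Suppose that $g$, in $G$ or in $\Aut(\EC)(C)$, preserves $M^\circ$ and fixes $c$. Apply proposition \ref{prop-inter} to $\gau S$ and to its translate by $g$. It gives $Q\cap gQ\neq\emptyset$. For $y\ne x$ in $\mathcal X$, the functions $\|S\|_y$ and $\|S^{-1}\|_y$ are bounded on the compact set $Q$. Hence $\|g\|_y$ and $\|g^{-1}\|_y$ are bounded independently of $g$. This proves the first assertion.

If $\EC$ is not semistable, write $\EC=\EC_1\oplus\EC_2$ with $\mathcal Hom(\EC_2,\EC_1)$ non-zero and positive. The connected group $1+\BC(\mathcal Hom(\EC_2,\EC_1))$ acts trivially on $H^\circ$ by \S\ref{ss-conv}(b). Its $C$-points are unbounded for a suitable $\|\cdot\|_y$, so $c$ cannot exist.
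\end{proof}

\subsection{Whittaker coinvariants in the cusps}\label{ss-cusp}

In this subsection $\EC$ is semistable, so that $J=\Aut(\EC)$ is a subgroup of $GL_n(\breve K)$. For $0<\eta\le1$, let $J_\eta$ be the group of $g\in J$ such that all entries of $g-1$ have absolute value $<\eta$. These pro-$p$ groups form a basis of neighbourhoods of $1$ in $J$.

\begin{nota}
Put $\omega_0=1$, and $\omega_i=\bigwedge^{ir}(S_1|\cdots|S_i)$ for $1\le i\le m$. Each $\omega_i$ with $i\geq1$ is a section of a positive bundle $\VC_i$, non-zero outside $x$ and invariant under $N$. Fix $\Sigma$ and $\kappa$ as in lemma \ref{lem-norm} for $\VC_1,\dots,\VC_m$, with $|\Sigma|\ge2$.

An open subset of $M^\circ$ is \emph{$j$-saturated} if it is the preimage of an open set under the family of functions
\[\|\omega_i\|_y\quad(1\le i\le m),\qquad \|S_i\|_y\quad(1\le i\le j),\qquad y\in\Sigma .\]
Such a set is stable under $J_\eta\times N_j$, and it is $j'$-saturated for $j'\ge j$.

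For $1\le j<m$, let $U_j=1+\uF_j\subset N_j$ be the unipotent radical of the upper parabolic subgroup with blocks $(j,m-j)$. We have $\uF_j^2=0$ and $\psi(1+X)=\psi_0(\chi(X))$, where $\chi(X)=\tr X_{j,j+1}$.
\end{nota}

\begin{propo}\label{prop-clean}
For each $\eta$ there is $A\ge1$ with the following property. Let $1\le j<m$ and $y\in\Sigma$, and let $W$ be a $j$-saturated open set on which
\[\|\omega_j\|_y>\kappa\|\omega_j\|\qquad\text{and}\qquad \|\omega_{j-1}\|_y\,\|\omega_{j+1}\|_y>A\,\|\omega_j\|_y^2 .\]
Then the $(U_j,\psi)$-coinvariants of $H^i_c(W,\SC)^{J_\eta}$ vanish for all $i$.
\end{propo}

\begin{proof}
There are finitely many pairs $(j,y)$, so we may fix one. By \S\ref{ss-sht}(ii), we may replace $(W,\SC)$ by $(W^\lambda,\Lambda)$, where $W^\lambda=W\cap M^\lambda$.

Let $t_y\in B^{\varphi=\varpi}$ have a simple zero at $y$. Write $\widehat\EC$ for the completion of $\EC$ at $y$, and $\EC_y$ for its fibre. Over a geometric point, subspaces and quotients of $\EC_y$ carry the induced norms, and every flag has an adapted orthonormal basis.

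\smallskip\noindent\textit{First step: small modifications at $y$.}
Let $\mathcal P_0$ be the set of decomposable $\omega\in\BC(\VC_j)$ with $|\varpi|\le\|\omega\|\le1$ and $\|\omega\|_y\ge\kappa\|\omega\|$. It is compact by lemma \ref{lem-norm}. Each $\omega\in\mathcal P_0$ defines a direct summand $F\subset\widehat\EC$ of rank $jr$. Let $\mathcal P$ be the space of pairs $(\omega,Z)$ with $\omega\in\mathcal P_0$ and $Z\in\Hom(\EC_y/F_y,F_y)$.

Lift $Z$ to $\widetilde Z\in\Hom(\widehat\EC/F,F)$. The lattice $(1+\widetilde Z/t_y)\widehat\EC$ does not depend on the lift. It contains $F$ as a direct summand, with quotient $\widehat\EC/F$. It defines a modification $\EC_Z$ of $\EC$ at $y$, with the same determinant.

Since $\EC$ is semistable, the isomorphisms $\gamma:\EC_Z\to\EC$ form a $J$-torsor over an open subset of $\mathcal P$ \cite[III.4.5]{FS}. Call $\gamma$ \emph{small} if $\|\gamma-1\|_{y'}<\eta$ for all $y'\in\Sigma\setminus\{y\}$. The small isomorphisms form a $J_\eta$-torsor over an open subset of $\mathcal P$ which contains $\{Z=0\}$.

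An isomorphism $\gamma$ induces a map $F_y\to\EC_y$, and $\gamma^{-1}$ induces a map $F_y^\perp\to\EC_y^\vee$. If $Z=0$ and $\gamma$ is small, then $\gamma\in J_\eta$, and these maps differ from the inclusions by maps of norm $<1$. This is an open condition. The compact sets $\{\|Z\|\le\epsilon\}$ decrease to $\{Z=0\}$ as $\epsilon\to0$. So there is $\epsilon>0$, depending only on $\eta$, $j$ and $y$, such that:
\begin{itemize}
\item[$(*)$] over $\{\|Z\|<\epsilon\}$ the small isomorphisms form a $J_\eta$-torsor, and each of them induces isometries $F_y\to(\gamma F)_y$ and $\EC_y/F_y\to\EC_y/(\gamma F)_y$.
\end{itemize}

\smallskip\noindent\textit{Second step: a symmetric correspondence.}
The residue at $y$ gives an exact sequence
\[0\to K\to\BC(\OC(y))\xrightarrow{\ \res\ }\mathbb A^1_y\to0.\]
Let $S\in W^\lambda$ and $Y\in\uF_j\otimes_K\BC(\OC(y))$. Let $F\subset\widehat\EC$ be the span of $S_1,\dots,S_j$, and put
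\[Z=S(y)\,\res(Y)\,S(y)^{-1}.\]
The summand $F$ is defined by $\omega_j$, which lies in $\mathcal P_0$ after multiplication by a power of $\varpi$. So $(*)$ applies to $(F,Z)$. Moreover $S(1+Y)$ is a morphism $\EC'\to\EC_Z$ which is an isomorphism outside $x$.

Let $\mathcal R$ be the space of triples $(S,Y,\gamma)$ with $\|Z\|<\epsilon$ and $\gamma:\EC_Z\to\EC$ small. For such a triple put
\[S'=\gamma\,S\,(1+Y).\]
We claim that $S'\in W^\lambda$. The matrices $\gamma$ and $1+Y$ are invertible at $x$, so $S'\in M^\lambda$. The determinant of $\gamma$ lies in $K^\times$ and has absolute value $1$, so $S'\in M^\circ$. We have $S'_i=\gamma S_i$ for $i\le j$, and $\omega_i(S')=(\bigwedge^{ir}\gamma)\,\omega_i(S)$ for all $i$. At a point $y'\ne y$ of $\Sigma$, the map $\gamma$ is an isometry. At $y$, the norms of these sections are computed from the norms on $F_y$ and $\EC_y/F_y$, so they are preserved by $(*)$. As $W$ is $j$-saturated, the claim follows.

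The map $Z'$ attached to $(S',-Y)$ corresponds to $-Z$ under the isometries of $(*)$, so $\|Z'\|=\|Z\|$. Also $S=\gamma^{-1}S'(1-Y)$, and $\gamma^{-1}$ is small. Therefore
\[\iota(S,Y,\gamma)=(S',-Y,\gamma^{-1})\]
is an involution of $\mathcal R$. It exchanges two commuting actions of $J_\eta\times U_j$, in which $(g,1+X)$ sends $(S,Y,\gamma)$ to
\[\bigl(gS(1-X),\,Y+X,\,\gamma g^{-1}\bigr)\qquad\text{and}\qquad\bigl(S,\,Y-X,\,g\gamma\bigr)\]
respectively. For the second action, $\mathcal R$ is a torsor over
\[\mathcal Q=\bigl\{(S,X)\in W^\lambda\times(\uF_j\otimes_K\mathbb A^1_y)\ :\ \|S(y)XS(y)^{-1}\|<\epsilon\bigr\}.\]
The geometric fibres of $\mathrm{pr}:\mathcal Q\to W^\lambda$ are open polydiscs of dimension $e=\dim_K\uF_j$.

\smallskip\noindent\textit{Third step: vanishing on the fibres.}
Let $\mathcal L$ be the local system on $\mathbb A^1_y$ attached to $\psi_0$ (or to $\psi_0^{-1}$) by the residue sequence. There is $R_0$ such that $R\Gamma_c(\Delta,\mathcal L)=0$ for every open disc $\Delta$ with centre $0$ and radius $>R_0$, over any extension of $C$. To see this, choose $a\in K$ with $\psi_0(a)\ne1$, and a closed disc in $\BC(\OC(y))\simeq\mathbb D$ which is centred at $0$ and contains $a$. This disc is a connected subgroup. Let $R_0$ bound its image in $\mathbb A^1_y$. It then acts on the preimage of $\Delta$, so $a$ acts trivially on the cohomology of this preimage by \S\ref{ss-conv}(b). Hence the $\psi_0^{\pm1}$-coinvariants vanish.

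Choose $A\geq 1$ with $\epsilon A^{1/r}>R_0$. Let $S$ be a geometric point of $W^\lambda$, and let $F_i\subset\EC_y$ be the span of $S_1(y),\dots,S_i(y)$. The block $S_i$ induces an isomorphism $\overline S_i:\FC_y\to F_i/F_{i-1}$. In orthonormal bases,
\[|\det\overline S_i|=\|\omega_i\|_y/\|\omega_{i-1}\|_y.\]
So $E=\overline S_{j+1}\overline S_j^{-1}$ satisfies $|\det E|>A$, whence $\|E\|>A^{1/r}$.

For $Z=S(y)XS(y)^{-1}$, let $\overline Z:F_{j+1}/F_j\to F_j/F_{j-1}$ be the induced map. Then $\overline Z\,\overline S_{j+1}=\overline S_jX_{j,j+1}$, so $\chi(X)=\tr(\overline ZE)$. Every $\overline Z$ lifts to a $Z$ of the same norm. Hence the fibre of $\mathrm{pr}$ at $S$ is the product of a disc of radius $\epsilon\|E\|>R_0$ and a polydisc, with $\chi$ as first projection. Therefore
\[R\,\mathrm{pr}_!\,\chi^*\mathcal L=0 .\]

\smallskip\noindent\textit{Last step.}
Extend $\psi$ to $J_\eta\times U_j$, trivially on $J_\eta$. By the third step and \S\ref{ss-conv}(a), the $\psi$-coinvariants of $H^*_c(\mathcal R,\Lambda)$ for the second action vanish. Because of $\iota$, so do the $\psi$-coinvariants for the first action.

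On the other hand, the ordinary coinvariants for the second action are $H^*_c(\mathcal Q,\Lambda)$. The trace map of $\mathrm{pr}$ identifies them with $H^{*-2e}_c(W^\lambda,\Lambda)$, equivariantly for the first action. Since the two actions commute, the $\psi$-coinvariants of $H^*_c(W^\lambda,\Lambda)$ under $J_\eta\times U_j$ vanish.
\end{proof}

\begin{corol}\label{cor-clean}
Fix $\eta$, $R>0$ and $2\le k\le m$. For $\delta>0$ put
\[W_\delta=\bigl\{S\in M^\circ\ :\ \|S_1\|<\delta,\ \ \|S_i\|<R\text{ for }2\le i\le k\bigr\}.\]
If $\delta$ is small enough, then $\bigl(H^0_c(W_\delta,\SC)^{J_\eta}\bigr)_{[k]}=0$.
\end{corol}

\begin{proof}
Let $S\in W_\delta$. Choose $y\in\Sigma$ with $\|\omega_i\|_y>\kappa\|\omega_i\|$ for all $i\geq 1$, and put $a_i=\|\omega_i\|_y/\|\omega_{i-1}\|_y$. Then $a_i\le\|S_i\|^r$, so $a_1<\delta^r$ and $a_i<R^r$ for $2\le i\le k$. If $a_{j+1}\le Aa_j$ for all $k\le j<m$, we get
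\[\|\det S\|_y=a_1\cdots a_m\le\delta^rR^{r(m-1)}A^{m^2}.\]
The left side is a positive constant on $M^\circ$, so this is impossible for small $\delta$.

Thus $W_\delta$ is covered by the finitely many open sets $W_{j,y}$, for $k\le j<m$ and $y\in\Sigma$, cut out in it by the two inequalities of proposition \ref{prop-clean}. (If $k=m$, this says that $W_\delta$ is empty.) These sets are $k$-saturated. Each intersection of some of them satisfies the hypotheses of that proposition for some $j\ge k$, and $U_j\subset N_k$. So the exact functor $((-)^{J_\eta})_{[k]}$ kills its cohomology in all degrees. We conclude by Mayer--Vietoris.
\end{proof}

\subsection{The persistence property}

\begin{thm}\label{thm-main}
For $2\le k\le m$, the space $H^\circ_{[k]}$ has no non-zero $V_k$-fixed vector. Consequently $H$ has the persistence property, and the Kirillov map $H\to\Ind_N^PH_{N,\psi}$ is injective.
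\end{thm}

\begin{proof}
By corollary \ref{cor-stab} we may assume that $\EC$ is semistable. Let $\bar c\in H^\circ_{[k]}$ be fixed by $V_k$, and lift it to $c\in H^\circ$. Choose $\eta$ such that $J_\eta$ fixes $c$, and $s<1$ such that $c\in H(\{\gau S<s\})$.

By lemma \ref{lem-gauge} there is $R$ such that every section $v$ of $\mathcal Hom(\FC,\EC)$ with $\gau v<\sqrt s$ satisfies $\|v\|<R$. Let $\delta$ be given by corollary \ref{cor-clean}, and choose $a\in K$ with $|a|>R/\delta$. Put
\[\phi_1=\max\bigl(\gau{S_1},\dots,\gau{S_k}\bigr),\qquad \phi_2=\max\bigl(\gau{S_1},\dots,\gau{S_{k-1}},\gau{S_k+aS_1}\bigr).\]
These functions are psh, bounded by $1$ and invariant under $N_k$. So the spaces $H_b=H(\{\phi_b<s\})$, for $b=1,2$, are stable under $N_k$.

The element $u=1+aE_{1,k}$ of $V_k$ carries $\{\phi_1<s\}$ to $\{\phi_2<s\}$. Thus $c\in H_1$ and $uc\in H_2$, and both classes have image $\bar c$. An exact functor commutes with intersections of subobjects, so
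\[\bar c\in(H_1)_{[k]}\cap(H_2)_{[k]}=(H_1\cap H_2)_{[k]}.\]
Where $\phi_1<\sqrt s$ and $\phi_2<\sqrt s$, we have $\|S_i\|<R$ for $i\le k$ and $\|S_k+aS_1\|<R$. Hence $\|S_1\|<R/|a|<\delta$ there. Proposition \ref{prop-inter} now gives $H_1\cap H_2\subset H(W_\delta)$.

So $\bar c$ is a $J_\eta$-fixed vector of $H(W_\delta)_{[k]}$, and it vanishes by corollary \ref{cor-clean}. As a representation of $N$, the space $H$ is the direct sum of the $H^\circ$ over all $h$. The last assertion therefore follows from lemma \ref{lem-crit}.
\end{proof}

\rem The map $S\mapsto(S^\vee)^{-1}$ identifies the space of modifications with the one attached to the dual bundles. So the theorem also holds for the other mirabolic subgroup, which is the one used in \cite[\S4]{Boy1}. When $\EC$ is semistable, the map $S\mapsto S^{-1}$ shows that it holds for $\Aut(\EC)$ as well.

\begin{corol}
Let $D=K$ and $z\in\Lambda^\times$, and view $\varpi$ as a central element of $G$. Every irreducible $GL_n(K)$-subrepresentation of $H/(\varpi-z)H$ is generic.
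\end{corol}

\begin{proof}
As a representation of $N$, this quotient is $\bigoplus_{0\le h<n}H^0_c(M^{(h)},\SC)$. Apply theorem \ref{thm-main} and lemma \ref{lem-crit}.
\end{proof}

\section{Applications and limits}

\subsection{Lattices}

Suppose now that $\xi$ is a representation on a finite free $\Zl$-module. Let $U\subset M/\KF$ be a quasi-compact open subspace, in the adic sense. The complex
\[R\Gamma_c(U,\SC_\xi)=R\varprojlim_aR\Gamma_c(U,\SC_{\xi/l^a})\]
is perfect, because Satake sheaves are universally locally acyclic \cite[IV.2.9]{FS}. Let $H_{\Zl}$ be the colimit of its $H^0$ over $U$ and $\KF$. The definitions of \S1 make sense over any algebra over the unramified closure $\Zl^{nr}$.

\begin{corol}\label{cor-lattice}
The module $H_{\Zl}$ is torsion free and $l$-adically separated. For $R=\Fl$, $\overline{\mathbb Z}_l$ or $\overline{\mathbb Q}_l$, the representation $H_{\Zl}\otimes R$ has the persistence property.
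\end{corol}

\begin{proof}
By corollary \ref{cor-inj} we have $H^{-1}_c(M,\SC_{\xi/l})=0$, so $H_{\Zl}$ is torsion free. Moreover $H_{\Zl}\otimes\Fl$ embeds in $H$, which settles the case $R=\Fl$.

By induction on $a$, corollary \ref{cor-inj} holds for $\SC_{\xi/l^a}$. Let $c$ be a class on $U\subset M^\circ/\KF$ which is divisible in $H_{\Zl}$ by every power of $l$. Choose $s<1$ and a quasi-compact $U'$ with $U\subset\{\gau S<s\}/\KF\subset U'$. By injectivity, $c$ vanishes in $H^0_c(U',\SC_{\xi/l^a})$ for all $a$. So it is infinitely divisible in the finitely generated module $H^0_c(U',\SC_\xi)$, and is zero. This proves separatedness, which passes to $H'=H_{\Zl}\otimes\Zl^{nr}$.

Let $\tau\subset H'$ be the largest degenerate subrepresentation. Its image in $H'/l$ is zero, so $\tau=l\tau'$ with $\tau'\simeq\tau$. By maximality $\tau'\subset\tau$. Hence $\tau=l\tau$, and $\tau=0$. For the two other rings $R$, the representation $H_{\Zl}\otimes R$ is a filtered union of finite direct sums of copies of $H'$, so it inherits the property.
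\end{proof}

We also obtain Ihara's lemma in its original form.

\begin{corol}
Let $\KF_1,\KF_2$ be compact open subgroups of $G$ which generate a non-compact subgroup. Then the map
\[H_{\Zl}^{\KF_1}\oplus H_{\Zl}^{\KF_2}\longrightarrow H_{\Zl}^{\KF_1\cap\KF_2}\]
is injective, with torsion free cokernel.
\end{corol}

\begin{proof}
The three modules are saturated in $H_{\Zl}$, so their reductions embed in $H$. By corollary \ref{cor-stab}, $H^{\KF_1}\cap H^{\KF_2}=0$. So the map is injective modulo $l$. The modules being torsion free and separated, the result follows.
\end{proof}

\subsection{Other cohomology groups}\label{ss-limits}

The theorem fails above the middle degree: $SL_2(K)$ acts trivially on the non-zero group $H^2_c$ of the Lubin--Tate curve.

It also fails for cohomology without supports, that is, for the contragredient of $H$. Take $G=GL_2(K)$, $\EC=\OC(1)^2$ and $\xi=\det$. Then $H=C_c^\infty(G)$, whose contragredient contains the trivial representation. For $l\ne2$, the representation $\det$ is a direct summand of $\mathrm{std}\otimes\mathrm{std}$. The same failure therefore occurs for the smooth two-dimensional space with two minuscule legs. The second half of Boyer's theorem is thus a special feature of the Lubin--Tate tower.

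Finally, when $\EC$ is not semistable, the middle cohomology vanishes. Our method says nothing about the first non-zero group in that case.

\end{document}
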